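\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Ex}{{\mathbb E}}
\newcommand{\BB}{{\mathbf B}}
\newcommand{\Hn}{{\mathcal H}^{n-1}}
\newcommand{\Nod}{{\mathcal Z}}
\newcommand{\la}{\lambda}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\newtheorem{theo}{{\sc Theorem}}[section]
\newtheorem{lem}[theo]{{\sc Lemma}}
\theoremstyle{definition}
\newtheorem{rem}[theo]{{\sc Remark}}

\title[Nodal sets do not concentrate]{Nodal sets of eigenfunctions on real analytic manifolds do not concentrate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study how the nodal set of a Laplace eigenfunction is distributed over a closed real analytic Riemannian manifold of any dimension. We show that a fraction $\varepsilon$ of the balls of wavelength size carries at most a fraction $C\sqrt{\varepsilon}$ of the nodal volume. Hence every weak limit of the normalized nodal measures is absolutely continuous, with a density in weak $L^2$. No assumption is made on the geodesic flow or on the sequence of eigenfunctions, and the exponent is attained on round spheres. We prove the same sharp bound for the doubling index. As an application, Berry's random wave conjecture implies an asymptotic formula for the nodal volume and the equidistribution of nodal sets.
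\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a closed connected real analytic Riemannian manifold of dimension $n\ge 2$. Our subject is the zero set of a real valued eigenfunction
\begin{equation}\label{Eigen}
-\Delta_g\phi_\la=\la^2\phi_\la,\qquad \phi_\la\not\equiv0,\qquad \la>0,
\end{equation}
as $\la\to\infty$. We write $\Nod_\la=\{\phi_\la=0\}$. Donnelly and Fefferman \cite{DF} proved Yau's conjecture for such manifolds:
\begin{equation}\label{Yau}
c\la\le \Hn(\Nod_\la)\le C\la .
\end{equation}
It is therefore natural to attach to $\phi_\la$ the measure
\begin{equation}\label{ZLa}
Z_\la(E)=\frac1\la\,\Hn(\Nod_\la\cap E).
\end{equation}
By (\ref{Yau}), every sequence of eigenfunctions with $\la_j\to\infty$ has a subsequence along which $Z_{\la_j}$ converges in the weak$^*$ sense. We refer to the limits as \textit{nodal limit measures}.

The estimate (\ref{Yau}) gives the mass of $Z_\la$ but does not say where this mass lies. The \textit{concentration problem} asks whether a nodal limit measure can have a singular part and, more generally, whether a fixed proportion of $\Nod_\la$ can be packed into a vanishing proportion of the balls of radius $1/\la$. Our main result is that neither can happen. We denote by $E_r$ the $r$-neighborhood of a set $E$.

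\begin{theo}\label{Main}
There is a constant $C=C(M,g)$ such that for every eigenfunction $\phi_\la$ and every Borel set $E\subset M$,
\begin{equation}\label{MainIneq}
\Hn(\Nod_\la\cap E)\le C\la\,\Vol(E_{1/\la})^{1/2}.
\end{equation}
Every nodal limit measure has the form $Z=\sigma\,d\Vol$, where
\begin{equation}\label{Density}
\Vol\{\sigma>t\}\le C t^{-2},\qquad t>0 .
\end{equation}
\end{theo}

The case $E=M$ of (\ref{MainIneq}) is the upper bound in (\ref{Yau}). By (\ref{Density}), the density $\sigma$ belongs to $L^p$ for all $p<2$. On every round sphere there is a nodal limit measure with $\sigma\notin L^2$, so the exponents cannot be improved (Remark \ref{Examples}). In the other direction, Logunov's lower bound \cite{Lo} for the nodal volume in balls of wavelength size gives $\sigma\ge c>0$. Thus every nodal limit measure has exactly the same null sets as the Riemannian volume.

Let us describe the background before giving the other results. Zelditch \cite{Z,Z1} raised the problem of finding the limits of the measures $Z_\la$, and conjectured that nodal sets become equidistributed when the geodesic flow is ergodic. In \cite{Z} he solved the corresponding problem for the complex zeros of quantum ergodic eigenfunctions. For real zeros, Han \cite{Ha} proved that the limits are comparable to the volume if the eigenfunctions are equidistributed at small scales. This applies to subsequences of density one on negatively curved analytic manifolds and on tori.

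A general eigenfunction, however, may be exponentially small on most of $M$, and its nodal set may be very dense there. The general estimate available from \cite{DF,Li} is $Z_\la(B(x,r))\le Cr^{n-1}$, which allows a limit to be the surface measure of a hypersurface. Counting zeros of the holomorphic extension, which is how that estimate is proved, cannot by itself exclude this. Indeed, on a flat torus the trigonometric polynomial
\begin{equation}\label{Trig}
\prod_{j=1}^{l}\sin(x_1-j/l^2)
\end{equation}
has the same growth in the complex domain as an eigenfunction of frequency $l$, and its zeros collapse onto $\{\sin x_1=0\}$. To our knowledge, absolute continuity of the nodal limit measures was not known even for spherical harmonics on $S^3$.

The problem is closely related to the local growth of eigenfunctions. Define the doubling index and the normalized nodal volume at the scale of the wavelength by
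$$
N_\la(x)=\log\frac{\sup_{B(x,2/\la)}|\phi_\la|}{\sup_{B(x,1/\la)}|\phi_\la|},\qquad
L_\la(x)=\la^{n-1}\Hn\big(\Nod_\la\cap B(x,1/\la)\big).
$$
It is shown in \cite{DF} that $N_\la\le C\la$ everywhere, and that the local growth is bounded outside a set of small volume. Nazarov, Polterovich and Sodin \cite{NPS} proposed to study the statistics of the doubling index, and Roy-Fortin \cite{RF} related its average on surfaces to the nodal length. The upper bound in (\ref{Yau}) says that $L_\la$ is bounded in $L^1$. This gives a tail of size $C/t$, which just fails to imply uniform integrability. We find the correct tail.

\begin{theo}\label{Tail}
There is a constant $C=C(M,g)$ such that for every eigenfunction and every $t>0$,
$$
\Vol\{N_\la>t\}+\Vol\{L_\la>t\}\le Ct^{-2}.
$$
In particular $N_\la$ and $L_\la$ are bounded in $L^p(M)$, uniformly in $\la$, for each $p<2$.
\end{theo}

Uniform integrability is what is needed to pass from the local statistics of an eigenfunction to its nodal volume. We use a formulation of Berry's random wave conjecture \cite{Be} of the kind introduced in \cite{ABL,In}. Let $F$ be the centered stationary Gaussian field on $\R^n$ whose spectral measure is the uniform probability measure on the unit sphere. Normalize $\int_M\phi_\la^2=\Vol(M)$. Given a nonempty open set $\Omega\subset M$, choose a point $x\in\Omega$ and an orthonormal frame of $T_xM$ uniformly at random. We call a sequence $\phi_{\la_j}$, $\la_j\to\infty$, \textit{locally Gaussian} if, for every $\Omega$, the random functions $w\mapsto\phi_{\la_j}(\exp_x(w/\la_j))$ converge in law to $F$ in $C^1_{\rm loc}(\R^n)$.

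\begin{theo}\label{Berry}
For every locally Gaussian sequence of eigenfunctions,
$$
Z_{\la_j}\longrightarrow\kappa_n\,d\Vol,\qquad
\kappa_n=\frac{\Gamma(\frac{n+1}2)}{\sqrt{\pi n}\;\Gamma(\frac n2)} .
$$
In particular $\Hn(\Nod_{\la_j})\sim\kappa_n\Vol(M)\,\la_j$.
\end{theo}

So on analytic manifolds the equidistribution of nodal sets follows from Berry's conjecture. We do not prove that conjecture.

All three theorems come from a local statement. We write $B_r\subset\R^n$ and $\BB_r\subset\C^n$ for the open balls of radius $r$ about the origin, and $|E|$ for Lebesgue measure.

\begin{theo}\label{Local}
Let $A\ge1$ and $0<r_1<r_2$. Let $a(x)$ be a real symmetric matrix function on $B_{20}$ with $A^{-1}I\le a\le AI$ and $\|a\|_{C^3}\le A$. Suppose that $u\not\equiv0$ is holomorphic in $\BB_{20}$, real on $B_{20}$, and satisfies
\begin{align}
\sup_{\BB_{20}}|u|&\le e^{A\la}\sup_{B_1}|u|,\label{H1}\\
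|\dv(a\nabla u)|&\le A\big(\la|\nabla u|+\la^2|u|\big)\quad\text{in }B_{20}.\label{H2}
\end{align}
If $\la\ge\la_0$, then for every measurable $E\subset B_{1/2}$,
$$
\int_E\log\frac{\sup_{B(x,r_2/\la)}|u|}{\sup_{B(x,r_1/\la)}|u|}\,dx\le C|E|^{1/2}.
$$
The constants $C$ and $\la_0$ depend only on $n,A,r_1,r_2$.
\end{theo}

The proof compares two estimates for one quantity. We regard the restriction of $u$ to the ball $B(x,1/\la)$ as a vector $U(x)$ in a Hilbert space, and consider
\begin{equation}\label{Quantity}
\log\frac{\|U+s\,\partial_\xi U\|\,\|U-s\,\partial_\xi U\|}{\|U\|^2}.
\end{equation}
If we integrate first along the lines of direction $\xi$, then analyticity gives an upper bound $Cs^2\la^2$. If we average first over $\xi$, then ellipticity gives a lower bound which is almost nonnegative everywhere, and is of order one where the local frequency of $u$ exceeds $1/s$.

\begin{rem}
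We compare our results with two recent papers, and record the origin of some of the tools.

1. Sartori \cite{Sa} proved an asymptotic law for the nodal length of a class of eigenfunctions on the flat two-dimensional torus. The main step is a bound for the moments of the doubling index, which uses the arithmetic of the frequencies. Sartori and Wigman \cite{SW} found the expected nodal volume of non-Gaussian random band-limited functions. There the possible concentration of nodal volume is singled out as a main obstacle, and it is overcome with the help of randomness. Theorem \ref{Tail} excludes concentration for each individual eigenfunction on each analytic manifold.

2. Lemma \ref{Line} below is a local form of Bernstein's inequality for the geometric mean, for which see Arestov \cite{Ar}. Its proof uses the classical devices of reflecting zeros into a half-plane and of composing with a function holomorphic in a half-plane, as in proofs of Kolmogorov's weak type theorem. Lemma \ref{Sub} says that $\log\|U\|$ is nearly subharmonic. It plays the role that Dong's inequality \cite{Do} for the logarithm of the energy density plays on surfaces.
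\end{rem}

\section{A Review of Growth Estimates}

We collect the standard facts that are used in the proofs. The letters $c,C$ denote positive constants which may change from line to line. They never depend on $\la$ or on the solution.

\subsection{Elliptic equations}\label{Elliptic}
Consider a linear second order operator whose coefficients are holomorphic and bounded by $A$ in $\BB_1$, are real on $B_1$, and whose principal matrix is at least $A^{-1}I$ on $B_1$. There are $\theta\in(0,1)$ and $C$, depending only on $A$ and the dimension, such that every solution $u$ in $B_1$ extends holomorphically to $\BB_\theta$, and
\begin{equation}\label{Extension}
\sup_{\BB_\theta}|u|\le C\sup_{B_1}|u| .
\end{equation}
See \cite{MN} and \cite[\S 7]{DF}.

We also need local boundedness \cite[Theorem 8.17]{GT}. If $A^{-1}I\le a\le AI$ and $|\dv(a\nabla u)|\le A(|\nabla u|+|u|)$ in $B_1$, then $u$ solves a linear equation with bounded coefficients, and
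\begin{equation}\label{Moser}
\sup_{B_{1/4}}|u|\le C\|u\|_{L^2(B_{1/2})}.
\end{equation}

\subsection{Eigenfunctions in coordinates}\label{Charts}
By the doubling estimate of \cite[Theorem 4.2]{DF}, we have $N_\la\le C\la$, and for every fixed ball $B\subset M$,
\begin{equation}\label{Doubling}
\sup_M|\phi_\la|\le e^{C_B\la}\sup_B|\phi_\la| .
\end{equation}
The function $e^{\la t}\phi_\la(x)$ is harmonic on $M\times\R$. By (\ref{Extension}), in an analytic chart about any point of $M$ the eigenfunction extends to a complex ball independent of $\la$, where it is bounded by $e^{C\la}\sup_M|\phi_\la|$. We shrink this ball so that the coefficients of the metric are holomorphic near its closure, and dilate the coordinates so that it becomes $\BB_{20}$. In these coordinates (\ref{Eigen}) reads
$$
\dv(a\nabla\phi_\la)=-\la^2\sqrt{\det g}\;\phi_\la,\qquad a=\sqrt{\det g}\;g^{-1}.
$$
Hence there are finitely many charts in each of which every eigenfunction satisfies (\ref{H1}) and (\ref{H2}) with a fixed $A$, and such that the images of $B_{1/2}$ cover $M$.

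\subsection{Functions of one variable}\label{OneVar}
Let $D_r=\{z\in\C:|z|<r\}$. Suppose that
\begin{equation}\label{Class}
f\text{ is holomorphic in }D_{16},\qquad|f|\le1,\qquad\max_{[-2,2]}|f|\ge e^{-m},\qquad m\ge1.
\end{equation}
Let $z_1,\dots,z_\nu$ be the zeros of $f$ in $\overline D_{10}$, listed with multiplicity, and write $f=f_0\prod_j(z-z_j)$. Then
\begin{equation}\label{Factor}
\nu\le Cm,\qquad\big|\log|f_0|\big|+|f_0'/f_0|\le C_0m\quad\text{in }D_5,
\end{equation}
with absolute constants. To see this, take $x_0\in[-2,2]$ with $|f(x_0)|\ge e^{-m}$. Jensen's formula for the discs of radii $12$ and $14$ about $x_0$ bounds $\nu$. We have $|f_0|\le1$ on $|z|=11$, hence in $D_{11}$, and $|f_0(x_0)|\ge12^{-\nu}e^{-m}$. Now apply Harnack's inequality and the gradient estimate to the nonnegative harmonic function $-\log|f_0|$ in $D_{10}$.

\subsection{Functions of several variables}
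Suppose that $u$ is holomorphic in $\BB_{20}$ and real on $B_{20}$, that $|u|\le1$, and that $\sup_{B_1}|u|\ge e^{-m}$ with $m\ge1$. Then
\begin{equation}\label{LogSquare}
\int_{B_4}\log^2|u|\,dx\le Cm^2,
\end{equation}
\begin{equation}\label{Crofton}
\Hn(\{u=0\}\cap B_1)\le Cm .
\end{equation}
For (\ref{LogSquare}), choose $x_0\in\overline B_1$ with $|u(x_0)|\ge e^{-m}$. For each real unit vector $e$, (\ref{Factor}) shows that $\log|u(x_0+\tau e)|$ has norm at most $Cm$ in $L^2(-5,5)$. We then integrate in polar coordinates about $x_0$.

The estimate (\ref{Crofton}) is from \cite[\S 6]{DF}. If $e$ is a coordinate vector and $x'\in e^\perp\cap B_1$, then by (\ref{Factor}) the number of zeros of $u(x'+\tau e)$ in $[-1,1]$ is at most $C\int_{-2}^2(1-\log|u(x'+\tau e)|)\,d\tau$. The measure of the zero set is at most the sum, over the $n$ coordinate directions, of the integrals of these numbers with respect to $x'$. So (\ref{Crofton}) follows from (\ref{LogSquare}).

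\subsection{Weak $L^2$}\label{Weak}
Let $k\ge0$ be a function on a finite measure space, and let $X=\sup_{t>0}t^2\mu\{k>t\}$. Integrating the distribution function gives
\begin{equation}\label{Kolmogorov}
\int_Ek^q\,d\mu\le C_q\,X^{q/2}\mu(E)^{1-q/2},\qquad0<q<2 .
\end{equation}
Conversely, if $\int_Ek\,d\mu\le C\mu(E)^{1/2}$ for all $E$, then taking $E=\{k>t\}$ gives $X\le C^2$.

\section{Proofs of the Theorems}

We begin with two lemmas. The first gives the upper bound for (\ref{Quantity}) along a line.

\begin{lem}\label{Line}
Let $f=(f_1,f_2,\dots)$ be a sequence of holomorphic functions in $D_{17}$, real on the real axis, with $\|f(z)\|^2=\sum_j|f_j(z)|^2\le1$. Assume that $f(x)\ne0$ on $[-2,2]$, and put $m=1-\log\max_{[-2,2]}\|f\|$. Let $\chi\ge0$ be a $C^3$ function supported in $[-2,2]$. Then for every $s>0$,
\begin{equation}\label{LineIneq}
\int\chi\,\log\frac{\|f+sf'\|\,\|f-sf'\|}{\|f\|^2}\,dx\le C\|\chi\|_{C^3}\,s^2m^2,
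\end{equation}
where $C$ is an absolute constant.
\end{lem}

\textsc{Proof of Lemma \ref{Line}}. We first prove (\ref{LineIneq}) for a single function $f$ which is real on the real axis and satisfies (\ref{Class}). Here real zeros are allowed. In the notation of Section \ref{OneVar}, put $z_j^*=\Re z_j-i|\Im z_j|$ and
$$
G(z)=\frac{f_0'(z)}{f_0(z)}+\sum_{j=1}^\nu\frac1{z-z_j^*}-i(C_0+1)m .
$$
For $z=x+iy$ with $|x|\le2$ and $0<y\le1$, (\ref{Factor}) gives
\begin{equation}\label{G}
\Im G\le-m,\qquad|G|\le Cm/y .
\end{equation}
On the real axis, away from the zeros of $f$, we have $\Re G=\Re(f'/f)=f'/f$. Therefore
\begin{equation}\label{Compare}
|1\pm sf'/f|\le|1\pm sG|\qquad\text{almost everywhere on }[-2,2].
\end{equation}

Since $G$ takes its values in the open lower half-plane, $1-s^2G^2$ avoids $(-\infty,1]$. So the principal logarithm $H=\log(1-s^2G^2)$ is holomorphic. By (\ref{G}) we have $|1\pm sG|\ge sm$, and thus
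\begin{equation}\label{HRange}
|\Im H|\le\pi,\qquad2\log(sm)\le\Re H\le\log(1+s^2|G|^2).
\end{equation}
We claim that
\begin{equation}\label{HBound}
|H(x+iy)|\le Cs^2m^2\,y^{-2}(1+|\log y|).
\end{equation}
If $s|G|\le1/2$, this follows from $|H|\le2s^2|G|^2$. If $s|G|>1/2$, then $sm\ge cy$ by (\ref{G}), and the claim follows from (\ref{HRange}).

Now consider
$$
I(y)=\int\Big(\chi(x)+iy\chi'(x)-\frac{y^2}2\chi''(x)\Big)H(x+iy)\,dx .
$$
Using $\partial_yH=i\partial_xH$ and integrating by parts, we find
$$
I'(y)=\frac{iy^2}2\int\chi'''(x)H(x+iy)\,dx .
$$
By (\ref{HBound}), for all $0<y\le1$,
$$
|I(y)|\le|I(1)|+\int_0^1|I'|\le C\|\chi\|_{C^3}s^2m^2 .
$$
We let $y\to0$ with $f$ and $s$ fixed. By (\ref{G}) and (\ref{HRange}) we have $H=O(1+|\log y|)$, so the terms of $I(y)$ containing $\chi'$ and $\chi''$ tend to zero. Since $\Re H$ is bounded below, Fatou's lemma gives
$$
\int\chi\log|1-s^2G(x)^2|\,dx\le C\|\chi\|_{C^3}s^2m^2 .
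$$
Together with (\ref{Compare}), this proves the scalar case.

For the general case, let $\gamma_j$ be independent standard real Gaussian variables and put $f_\gamma=\sum_j\gamma_jf_j$. The series converges in mean square in the space of square integrable holomorphic functions on $D_{17}$, and $\Ex\int_{D_{17}}|f_\gamma|^2\le C$. Hence $S=\sup_{D_{16}}|f_\gamma|$ satisfies $\Ex S^2\le C$. Let $x_0\in[-2,2]$ be a point where $\|f\|$ is largest. Then $f_\gamma(x_0)=\|f(x_0)\|\gamma_0$ with $\gamma_0$ a standard Gaussian variable. Almost surely $f_\gamma/S$ satisfies (\ref{Class}) with $m$ replaced by
$$
m_\gamma=m+\log^+S+\big|\log|\gamma_0|\big|,\qquad\text{and}\qquad\Ex\,m_\gamma^2\le Cm^2 .
$$
We apply the scalar case to $f_\gamma/S$ and take expectations. For real $x$ and $\tau\in\{0,s,-s\}$,
$$
\Ex\log|f_\gamma(x)+\tau f_\gamma'(x)|=\log\|f(x)+\tau f'(x)\|+\Ex\log|\gamma_0| ,
$$
and the constants cancel in (\ref{LineIneq}). The order of integration can be changed, because $\log|f_\gamma|$ and the positive parts of $\log|f_\gamma\pm sf_\gamma'|$ are jointly integrable in $\gamma$ and $x\in[-2,2]$. \qed
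\medskip

The second lemma gives the lower bound for the average over directions.

\begin{lem}\label{Average}
Let $n\ge2$, let $\alpha\in\R^n$, and let $Q$ be a nonnegative symmetric $n\times n$ matrix. If $\eta$ is a standard Gaussian vector in $\R^n$, then
$$
\Ex\log\big((1+\alpha\cdot\eta)^2+Q\eta\cdot\eta\big)\ \ge\ c_0\,\mathbf 1_{\{|\alpha|^2+\tr Q\ge1\}}-4\big(|\alpha|^2-\tr Q\big)_+ ,
$$
where $c_0>0$ is an absolute constant.
\end{lem}

\textsc{Proof of Lemma \ref{Average}}. By the spectral theorem, $Q$ is a convex combination of matrices $\beta\beta^T$ with $\beta\in\R^n$ and $|\beta|^2=\tr Q$. The logarithm is concave, so we may assume $Q=\beta\beta^T$. The left side is then $2\,\Ex\log|1+\zeta\cdot\eta|$, where $\zeta=\alpha+i\beta$.

Choose orthonormal coordinates so that $\alpha$ and $\beta$ lie in the first coordinate plane, and write $(\eta_1,\eta_2)=R(\cos\vartheta,\sin\vartheta)$. Then $\vartheta$ is uniform and independent of $R$, and $\Ex R^2=2$. With $\zeta_\pm=\frac12(\zeta_1\mp i\zeta_2)$ we have
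$$
\zeta\cdot\eta=R\zeta_+e^{i\vartheta}+R\zeta_-e^{-i\vartheta},\qquad
4\zeta_+\zeta_-=\zeta_1^2+\zeta_2^2,\qquad
|\zeta_+|^2+|\zeta_-|^2=\tfrac12|\zeta|^2 .
$$
Let $\omega=\frac12\big(1+\sqrt{1-R^2(\zeta_1^2+\zeta_2^2)}\big)$, where the square root has nonnegative real part. Since $\omega+R^2\zeta_+\zeta_-/\omega=1$,
$$
1+\zeta\cdot\eta=\omega^{-1}\big(\omega+R\zeta_+e^{i\vartheta}\big)\big(\omega+R\zeta_-e^{-i\vartheta}\big).
$$
By Jensen's formula, the mean of $\log|1+\zeta\cdot\eta|$ over $\vartheta$ is
$$
\log\max(|\omega|,R|\zeta_+|)+\log\max(|\omega|,R|\zeta_-|)-\log|\omega|
\ \ge\ \log\max\big(|\omega|,\tfrac12R|\zeta|\big).
$$
Put $d=(|\alpha|^2-|\beta|^2)_+$, so that $\Re(\zeta_1^2+\zeta_2^2)\le d$. From $(\Re\sqrt z)^2\ge\Re z$ we get $|\omega|\ge\frac12(1+(1-R^2d)_+)$, and so $\log|\omega|\ge-R^2d$. The mean over $\vartheta$ is therefore at least $\log^+(R|\zeta|/2)-R^2d$. Since $|\zeta|^2=|\alpha|^2+\tr Q$, averaging over $R$ gives the lemma with $c_0=2\,\Ex\log^+(R/2)$. \qed
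\medskip

\textsc{Proof of Theorem \ref{Local}}. We assume $\la\ge1$ and normalize $\sup_{\BB_{20}}|u|=1$. Define a smooth probability density by
$$
\rho(w)=c_ne^{-\psi(w)},\qquad\psi(w)=\frac1{1-|w|^2}\quad\text{for }|w|<1,
$$
and $\rho=0$ elsewhere. For $z\in\BB_{19}$ let $U(z)\in L^2(B_1,\rho\,dw)$ be the function $w\mapsto u(z+w/\la)$. Then $U$ is holomorphic and $\|U\|\le1$. For real $x$ the vector $U(x)$ is real, and it is nonzero because $u$ is analytic. We set
$$
v(x)=\log\|U(x)\|,\qquad u_x(w)=\frac{u(x+w/\la)}{\|U(x)\|},
$$
$$
k(x)^2=\int a(x)\nabla u_x\cdot\nabla u_x\;\rho\,dw,\qquad
\mu(x)=\int u_x\nabla u_x\;\rho\,dw .
$$
The continuous function $k$ is the local frequency of $u$ in units of $\la$. Note that
\begin{equation}\label{GradV}
\nabla v=\la\mu,\qquad|\mu|\le Ck .
\end{equation}
By Jensen's inequality,
$$
v(x)^2\le\int\log^2|u(x+w/\la)|\,\rho(w)\,dw .
$$
Hence (\ref{H1}) and (\ref{LogSquare}) give
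\begin{equation}\label{VBounds}
\int_{B_3}v^2\,dx\le C\la^2,\qquad\sup_{B_3}|v|\le C\la^{1+n/2}.
\end{equation}

The equation enters through the next lemma. What matters is that the exponent $q$ is less than $2$.

\begin{lem}\label{Sub}
Let $q=2-\frac1{n+2}$. For $x\in B_2$,
$$
2\,a(x)\mu(x)\cdot\mu(x)-k(x)^2\le C\,(1+k(x))^{q}.
$$
\end{lem}

\textsc{Proof of Lemma \ref{Sub}}. Fix $x$ and write $a_0=a(x)$ and $\tilde a(w)=a(x+w/\la)$. Let $\langle\,\cdot\,\rangle$ denote the average with respect to the probability measure $u_x^2\rho\,dw$, and let $P^2=\langle a_0\nabla\psi\cdot\nabla\psi\rangle$. An integration by parts gives $\mu=\frac12\langle\nabla\psi\rangle$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{MuP}
2\,a_0\mu\cdot\mu\le\tfrac12P^2 .
\end{equation}
By (\ref{H2}) we have $|\dv(\tilde a\nabla u_x)|\le A(|\nabla u_x|+|u_x|)$. We integrate the identity
$$
\tfrac12\dv(\tilde a\nabla u_x^2)=\tilde a\nabla u_x\cdot\nabla u_x+u_x\dv(\tilde a\nabla u_x)
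$$
against $\rho$, and move the derivatives on the left side onto $\rho$. The result is
$$
\tfrac12\big\langle\tilde a\nabla\psi\cdot\nabla\psi-\dv(\tilde a\nabla\psi)\big\rangle
=\int\tilde a\nabla u_x\cdot\nabla u_x\,\rho\,dw+O(1+k).
$$
Since $|\nabla\psi|=2|w|\psi^2$ and $|\nabla^2\psi|\le C\psi^3$, we have $|\dv(\tilde a\nabla\psi)|\le C(1+|\nabla\psi|)^{3/2}$. By H\"older's inequality,
\begin{equation}\label{Energy}
\tfrac12\langle\tilde a\nabla\psi\cdot\nabla\psi\rangle
=\int\tilde a\nabla u_x\cdot\nabla u_x\,\rho\,dw+O\big(1+k+P^{3/2}\big).
\end{equation}
The matrices $\tilde a$ and $a_0$ are comparable, so (\ref{Energy}) shows first that $1+P$ and $1+k$ are comparable. Since $\tilde a=a_0+O(1/\la)$, it then gives
\begin{equation}\label{PK}
\tfrac12P^2-k^2\le C(1+k)^{3/2}+C\la^{-1}(1+k)^2 .
\end{equation}

For the last term we need a crude bound on $k$. We have $u_x^2\le e^{2|v|}$, so $u_x^2e^{-\psi}\le e^{-\psi/2}$ on the set where $\psi>4|v|$. Splitting the integral accordingly and using (\ref{VBounds}), we obtain
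$$
P^2\le C\langle\psi^4\rangle\le C(1+v^4)\le C\la^{2n+4}.
$$
Thus $1+k\le C\la^{n+2}$, that is, $\la^{-1}\le C(1+k)^{-1/(n+2)}$. Since $q>3/2$, the lemma follows from (\ref{MuP}) and (\ref{PK}). \qed
\medskip

We continue the proof of the theorem. Fix $\chi\in C_c^\infty(B_2)$ with $0\le\chi\le1$ and $\chi=1$ on $B_1$. Let $p(x,\xi)$ be the density of the centered Gaussian vector $\xi\in\R^n$ with covariance $a(x)$. For $t>0$ put $s=1/(\la t)$ and
$$
J_t(x)=\int_{\R^n}\log\frac{\|U(x)+s\,\partial_\xi U(x)\|\,\|U(x)-s\,\partial_\xi U(x)\|}{\|U(x)\|^2}\;p(x,\xi)\,d\xi ,
$$
where $\partial_\xi=\xi\cdot\nabla_x$. We estimate $\int\chi J_t\,dx$ from both sides. The function $\|\nabla U\|/\|U\|$ is bounded on $B_2$, so the positive part of the integrand is integrable and we may integrate in any order.

\medskip
\textit{Upper bound.} Fix $\xi\ne0$ and let $e=\xi/|\xi|$. The function $\chi_\xi=\chi\,p(\cdot,\xi)$ satisfies $\|\chi_\xi\|_{C^3}\le C\exp(-c|\xi|^2)$. For $x'\in e^\perp\cap B_2$, we apply Lemma \ref{Line} to the coordinates of $z\mapsto U(x'+ze)$ in a real orthonormal basis, with the weight $\chi_\xi$ and with $s|\xi|$ in place of $s$. The parameter $m=m(x')$ of that lemma satisfies
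$$
m(x')^2\le\frac14\int_{-2}^2\big(1-v(x'+\tau e)\big)^2\,d\tau .
$$
All these segments lie in $B_3$, so $\int m(x')^2dx'\le C\la^2$ by (\ref{VBounds}). Integrating in $x'$ and then in $\xi$, we get
\begin{equation}\label{Upper}
\int\chi J_t\,dx\le Cs^2\la^2=Ct^{-2}.
\end{equation}

\medskip
\textit{Lower bound.} Fix $x\in B_2$. Since $p(x,\xi)$ is even in $\xi$,
$$
J_t(x)=\Ex\log\big\|u_x+t^{-1}\xi\cdot\nabla u_x\big\|^2,\qquad\xi=a(x)^{1/2}\eta,
$$
with $\eta$ a standard Gaussian vector. Write $\nabla u_x=\mu u_x+b$. The components of $b$ are orthogonal to the unit vector $u_x$ in $L^2(\rho)$. Hence
$$
\big\|u_x+t^{-1}\xi\cdot\nabla u_x\big\|^2=(1+\alpha\cdot\eta)^2+Q\eta\cdot\eta,
$$
where $\alpha=t^{-1}a(x)^{1/2}\mu$ and $Q\eta\cdot\eta=t^{-2}\|\xi\cdot b\|^2$. By the definition of $k$,
$$
|\alpha|^2+\tr Q=\frac{k^2}{t^2},\qquad|\alpha|^2-\tr Q=\frac{2\,a\mu\cdot\mu-k^2}{t^2}.
$$
Lemmas \ref{Average} and \ref{Sub} now give
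\begin{equation}\label{Lower}
J_t(x)\ge c_0\mathbf 1_{\{k(x)>t\}}-Ct^{-2}(1+k(x))^q .
\end{equation}

\medskip
\textit{The distribution of $k$.} Let $X=\sup_{t>0}t^2\int_{\{k>t\}}\chi\,dx$. This is finite, because $k$ is bounded on $B_2$. Combining (\ref{Upper}) and (\ref{Lower}), and applying (\ref{Kolmogorov}) to the measure $\chi\,dx$, we find
$$
X\le C+C\int(1+k)^q\chi\,dx\le C+CX^{q/2}.
$$
As $q<2$, it follows that $X\le C$. By (\ref{Kolmogorov}) again,
\begin{equation}\label{KWeak}
\int_Ek\,dx\le C|E|^{1/2}\qquad\text{for all measurable }E\subset B_1 .
\end{equation}

\medskip
\textit{From $k$ to the doubling index.} It is enough to treat $r_1=2$. Indeed, if $r_1>2$ we may decrease it. If $r_1<2$ we replace $\la$ by the larger number $2\la/r_1$, which preserves (\ref{H1}) and (\ref{H2}), and we replace $r_2$ by $2r_2/r_1$.

Let $\la\ge2(r_2+1)$ and $x\in B_{1/2}$. Suppose that the maximum of $|u|$ on $\overline B(x,r_2/\la)$ is attained at $x+h$. For every $y\in B(x,\frac1{4\la})$, the estimate (\ref{Moser}) and the definition of $v$ give
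$$
\log|u(x+h)|\le v(y+h)+C,\qquad v(y)\le\log\sup_{B(x,2/\la)}|u| .
$$
By (\ref{GradV}), $v(y+h)-v(y)\le C\int_0^1k(y+\tau h)\,d\tau$. Averaging over $y$, we obtain
$$
\log\frac{\sup_{B(x,r_2/\la)}|u|}{\sup_{B(x,2/\la)}|u|}\le C+C\la^n\int_{|h'|<(r_2+1)/\la}k(x+h')\,dh' .
$$
We integrate over $x\in E$ and apply (\ref{KWeak}) to the translates $E+h'\subset B_1$. This proves Theorem \ref{Local}. \qed
\medskip

\textsc{The Proofs of Theorems \ref{Main} and \ref{Tail}}. When $\la$ stays in a bounded range, $N_\la$ and $L_\la$ are bounded by Section \ref{Charts} and (\ref{Yau}), and $\Vol(E_{1/\la})\ge c$ for nonempty $E$. So we may assume that $\la$ is large. We work in the charts of Section \ref{Charts}, where Riemannian and Euclidean distances and measures are comparable.

Theorem \ref{Local}, with $r_1$ small and $r_2$ large, gives $\int_EN_\la\,d\Vol\le C\Vol(E)^{1/2}$ for all measurable $E\subset M$. By Section \ref{Weak}, this is the estimate for $N_\la$ in Theorem \ref{Tail}.

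Next let $x\in B_{1/2}$ in one of the charts. The function $w\mapsto\phi_\la(x+w/\la)$ solves an equation of the type considered in Section \ref{Elliptic}, with constants independent of $x$ and $\la$. We use (\ref{Extension}), and then (\ref{Crofton}) after a dilation by $r_1=\theta/20$. For Euclidean balls this gives
$$
\la^{n-1}\Hn\big(\Nod_\la\cap B(x,r_1/\la)\big)\le C+C\log\frac{\sup_{B(x,1/\la)}|\phi_\la|}{\sup_{B(x,r_1/\la)}|\phi_\la|}.
$$
Returning to geodesic balls, fix a sufficiently small $\delta\in(0,1)$ and put
$$
\ell(x)=\la^{n-1}\Hn(\Nod_\la\cap B(x,\delta/\la)).
$$
Theorem \ref{Local} shows that
\begin{equation}\label{Ell}
\int_E\ell\,d\Vol\le C\Vol(E)^{1/2}\qquad\text{for all measurable }E\subset M .
\end{equation}
On the other hand, for every Borel set $E$, Fubini's theorem gives
\begin{equation}\label{Fubini}
\int_{E_{1/\la}}\ell\,d\Vol\ge\la^{n-1}\int_{\Nod_\la\cap E}\Vol\big(B(y,\delta/\la)\big)\,d\Hn(y)\ge c\,Z_\la(E).
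\end{equation}
These two inequalities prove (\ref{MainIneq}).

Applying (\ref{Fubini}) to the ball $B(x,1/\la)$, we get $L_\la(x)\le C\la^n\int_{B(x,2/\la)}\ell\,d\Vol$. Therefore $\int_EL_\la\le C\int\ell\,W$, where $W(y)=\la^n\Vol(E\cap B(y,2/\la))$. We have $0\le W\le C$ and $\int W\le C\Vol(E)$. By (\ref{Ell}) and Chebyshev's inequality,
$$
\int\ell\,W\,d\Vol=\int_0^C\!\!\int_{\{W>\tau\}}\ell\,d\Vol\,d\tau\le C\int_0^C\Big(\frac{\Vol(E)}\tau\Big)^{1/2}d\tau\le C\Vol(E)^{1/2}.
$$
By Section \ref{Weak}, this completes the proof of Theorem \ref{Tail}.

Finally, suppose that $Z_{\la_j}\to Z$. Let $\Omega$ be open, and let $f\in C_c(\Omega)$ with $0\le f\le1$. For large $j$ the $1/\la_j$-neighborhood of the support of $f$ lies in $\Omega$. So (\ref{MainIneq}) gives $\int f\,dZ\le C\Vol(\Omega)^{1/2}$, and hence $Z(\Omega)\le C\Vol(\Omega)^{1/2}$. By outer regularity of the volume, $Z(E)\le C\Vol(E)^{1/2}$ for all Borel sets $E$. Thus $Z$ is absolutely continuous, and its density satisfies (\ref{Density}) by Section \ref{Weak}. \qed
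\medskip

\textsc{Proof of Theorem \ref{Berry}}. Choose a continuous function $\beta\ge0$ with compact support in $[0,1)$ and $\int_{\R^n}\beta(|w|)\,dw=1$. Define
$$
\Lambda_j(x)=\la_j^{n-1}\int_{\Nod_{\la_j}}\beta\big(\la_j\,{\rm dist}(x,y)\big)\,d\Hn(y),\qquad
\Lambda(G)=\int_{\{G=0\}}\beta(|w|)\,d\Hn(w).
$$
By the implicit function theorem, $\Lambda$ is continuous in the $C^1$ topology at every $G$ which has no critical zero in $\overline B_1$. The field $F$ almost surely has this property, by Bulinskaya's lemma. Moreover $F(0)$ has variance one, and $\nabla F(0)$ is independent of $F(0)$ with covariance $n^{-1}I$. So the Kac--Rice formula gives
$$
\Ex\,\Lambda(F)=(2\pi)^{-1/2}\,\Ex|\nabla F(0)|=\kappa_n .
$$
See \cite[Chapter 6]{AW} for both facts.

In normal coordinates dilated by $\la_j$, the metric tends uniformly to the Euclidean one. Hence $\Lambda_j(x)=(1+o(1))\Lambda\big(\phi_{\la_j}(\exp_x(\cdot/\la_j))\big)$, uniformly in $x$. It follows that, for $x$ chosen at random in a nonempty open set $\Omega$, the variables $\Lambda_j(x)$ converge in law to $\Lambda(F)$. Since $\Lambda_j\le CL_{\la_j}$, Theorem \ref{Tail} shows that they are bounded in $L^{3/2}$. So their expectations converge as well:
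$$
\int_\Omega\Lambda_j\,d\Vol\longrightarrow\kappa_n\Vol(\Omega).
$$
This holds for every open set, including $M$, and so $\Lambda_j\,d\Vol\to\kappa_n\,d\Vol$ weakly. For $f\in C(M)$ we have $\int f\Lambda_j\,d\Vol=\int f_j\,dZ_{\la_j}$, where
$$
f_j(y)=\la_j^n\int f(x)\,\beta(\la_j\,{\rm dist}(x,y))\,d\Vol(x).
$$
The functions $f_j$ tend uniformly to $f$, and the masses of $Z_{\la_j}$ are bounded. Therefore $Z_{\la_j}\to\kappa_n\,d\Vol$. \qed

\begin{rem}\label{Examples}
We close with an example, an extension and a question.

1. On $S^n\subset\R^{n+1}$ take $\phi_\la=\Re(x_1+ix_2)^l$, so that $\la^2=l(l+n-1)$. The nodal set consists of $l$ great hyperspheres, which meet at equal angles $\pi/l$ along $\Sigma=\{x_1=x_2=0\}$. As $l\to\infty$,
$$
Z_\la\longrightarrow\frac{d\Vol}{\pi\sqrt{x_1^2+x_2^2}} .
$$
This density is in weak $L^2$ and not in $L^2$. For $1/\la\le r\le1$, the set $\Sigma_r$ has volume comparable to $r^2$, while $Z_\la(\Sigma_r)$ is comparable to $r$. So Theorem \ref{Main} is sharp in every dimension. At distance $r$ from $\Sigma$, with $C/\la\le r\le c$, both $N_\la$ and $L_\la$ are comparable to $1/r$. So Theorem \ref{Tail} is sharp too. The polynomials (\ref{Trig}) show that (\ref{H2}) cannot be dropped from Theorem \ref{Local}.

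2. Theorems \ref{Main} and \ref{Tail} hold, with $\la=1/h\ge1$, for real solutions of $(-h^2\Delta_g+V)\phi=\mathcal E\phi$, where $V$ is real analytic and $\mathcal E$ stays in a bounded interval. The classically forbidden region is included. Indeed, for a large constant $K$, the function $\phi(x)e^{\la t_1}\cos(\la t_2)$ is annihilated by
$$
\Delta_g+(K+\mathcal E-V)\,\partial_{t_1}^2+K\,\partial_{t_2}^2 ,
$$
which is elliptic, analytic and independent of $h$. The estimate (\ref{Extension}) and the three-ball inequality for this operator give the statements of Section \ref{Charts}, and the rest of the proof is unchanged.

3. For a smooth hypersurface $Y\subset M$ and a nodal limit measure $Z$, Theorem \ref{Main} gives $Z(Y_r)\le Cr^{1/2}$. In the example above, with $Y=\{x_2=0\}$, the mass $Z(Y_r)$ is comparable to $r\log(1/r)$. Is $Z(Y_r)=O(r\log(1/r))$ for every nodal limit measure and every real analytic hypersurface?
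\end{rem}

\begin{thebibliography}{NPS}

\bibitem[ABL]{ABL} M. Abert, N. Bergeron and E. Le Masson, \textit{Eigenfunctions and random waves in the Benjamini--Schramm limit}, arXiv:1810.05601.

\bibitem[Ar]{Ar} V. V. Arestov, \textit{On integral inequalities for trigonometric polynomials and their derivatives}, Math. USSR-Izv. 18 (1982), 1--17.

\bibitem[AW]{AW} J.-M. Aza\"{\i}s and M. Wschebor, \textit{Level Sets and Extrema of Random Processes and Fields}, Wiley, 2009.

\bibitem[Be]{Be} M. V. Berry, \textit{Regular and irregular semiclassical wavefunctions}, J. Phys. A 10 (1977), 2083--2091.

\bibitem[Do]{Do} R.-T. Dong, \textit{Nodal sets of eigenfunctions on Riemann surfaces}, J. Differential Geom. 36 (1992), 493--506.

\bibitem[DF]{DF} H. Donnelly and C. Fefferman, \textit{Nodal sets of eigenfunctions on Riemannian manifolds}, Invent. Math. 93 (1988), 161--183.

\bibitem[GT]{GT} D. Gilbarg and N. S. Trudinger, \textit{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

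\bibitem[Ha]{Ha} X. Han, \textit{Distribution of the nodal sets of eigenfunctions on analytic manifolds}, J. Spectr. Theory 8 (2018).

\bibitem[In]{In} M. Ingremeau, \textit{Local weak limits of Laplace eigenfunctions}, Tunis. J. Math. 3 (2021).

\bibitem[Li]{Li} F.-H. Lin, \textit{Nodal sets of solutions of elliptic and parabolic equations}, Comm. Pure Appl. Math. 44 (1991), 287--308.

\bibitem[Lo]{Lo} A. Logunov, \textit{Nodal sets of Laplace eigenfunctions: proof of Nadirashvili's conjecture and of the lower bound in Yau's conjecture}, Ann. of Math. 187 (2018), 241--262.

\bibitem[MN]{MN} C. B. Morrey and L. Nirenberg, \textit{On the analyticity of the solutions of linear elliptic systems of partial differential equations}, Comm. Pure Appl. Math. 10 (1957), 271--290.

\bibitem[NPS]{NPS} F. Nazarov, L. Polterovich and M. Sodin, \textit{Sign and area in nodal geometry of Laplace eigenfunctions}, Amer. J. Math. 127 (2005), 879--910.

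\bibitem[RF]{RF} G. Roy-Fortin, \textit{Nodal sets and growth exponents of Laplace eigenfunctions on surfaces}, Anal. PDE 8 (2015), 223--255.

\bibitem[Sa]{Sa} A. Sartori, \textit{Asymptotic nodal length and log-integrability of toral eigenfunctions}, Comm. Math. Phys. 402 (2023).

\bibitem[SW]{SW} A. Sartori and I. Wigman, \textit{The expected nodal volume of non-Gaussian random band-limited functions, and their doubling index}, Forum Math. Sigma.

\bibitem[Z]{Z} S. Zelditch, \textit{Complex zeros of real ergodic eigenfunctions}, Invent. Math. 167 (2007), 419--443.

\bibitem[Z1]{Z1} S. Zelditch, \textit{Eigenfunctions and nodal sets}, Surveys in Differential Geometry 18 (2013), 237--308.

\end{thebibliography}

\end{document}
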